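\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\newtheorem{rems}[theor]{Remarks}
\newtheorem{Example}[theor]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
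\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title{The hyperbolic Ax-Lindemann-Weierstra\ss{} theorem at finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

\subsection{Orders of contact in bi-algebraic geometry.}
Let $X$ be an open subset of a complex algebraic variety, $S$ an irreducible $n$-dimensional subvariety of a projective space, and $\pi:X\to S$ a transcendental holomorphic map. Theorems of Ax-Lindemann-Weierstra\ss{} type describe the algebraic subvarieties $Y$ of $X$ whose image lies in a proper subvariety $V$ of $S$. An inclusion $\pi(Y)\subset V$ is a contact of infinite order. We ask which finite order of contact already has geometric consequences.

Let $y$ be a smooth point of $Y$ and $k=\dim Y\ge1$. For a homogeneous form $s$, dehomogenised at $\pi(y)$, write $\ord_y s$ for the order of vanishing at $y$ of $s\circ\pi_{|Y}$. If $V$ is defined by forms $s_1,\dots,s_l$, the {\em order of contact} of $Y$ with $V$ at $y$ is $\min_i\ord_y s_i$. When $\pi(Y)$ is Zariski dense in $S$, put
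$$\tau_{Y,y}(d)=\max\{\ord_y s\;:\;\deg s=d,\ s_{|S}\neq0\}.$$
The forms of degree $d$ on $S$ span a space of dimension greater than $d^n/n!$, and vanishing to order $T$ imposes at most $T^k$ linear conditions. Therefore
\begin{equation}\label{count}
\tau_{Y,y}(d)\ \ge\ \big\lfloor (d^n/n!)^{1/k}\big\rfloor .
\end{equation}
The problem is to decide when this is the true order of magnitude.

\begin{Example}
Let $\pi:\CC^n\to(\CC^*)^n$ be the exponential map and $Y$ a line whose direction has $\QQ$-linearly independent coordinates. Monomials restrict to exponentials with distinct frequencies, so $\tau_{Y,y}(d)=\binom{d+n}{n}-1$. Here \eqref{count} is sharp.
\end{Example}

\begin{Example}\label{ex2}
Take $n=3$ and $Y=Y_1\times\CC$, where $Y_1\subset\CC^2$ is a line of irrational slope. Forms in the first two variables give $\tau_{Y,y}(d)\ge\binom{d+2}{2}-1$, which is much larger than $d^{3/2}$. Notice that $\pi(Y)$ meets a translate of a proper subtorus along a curve through $\pi(y)$.
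\end{Example}

\subsection{The hyperbolic theorem at finite order.}
From now on $\pi:X\to S=\Gamma\backslash X$ is the uniformisation of an arithmetic variety of dimension $n$, attached to an adjoint $\QQ$-group $\G$ (see section~\ref{not}). Klingler, Ullmo and Yafaev \cite{KUY} proved that if $Y\subset X$ is an irreducible algebraic subvariety and $\pi(Y)\subset V$, then $\pi(Y)$ lies in a weakly special subvariety of $V$. Our main result replaces the inclusion by a contact of finite order at one point, with the best possible exponents.

\begin{theor}\label{main}
For every $e\ge1$ there is a constant $C=C(S,e)$ with the following property. Let $Y\subset X$ be an irreducible algebraic subvariety of dimension $k\geq 1$ and degree at most $e$, and let $y$ be a smooth point of $Y$. Let $V\subsetneq S$ be defined by forms of degree at most $d$, and let $T$ be the order of contact of $Y$ with $V$ at $y$.
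\begin{itemize}
\item[(i)] If $T>Cd^{n}$, then $\pi(Y)$ lies in a weakly special subvariety of $V$.
\item[(ii)] If $T>Cd^{n/\kappa}$ for an integer $1\le\kappa\le k$, then there is a weakly special subdomain $X'\neq X$ containing $y$ such that $\dim_y(Y\cap X')>k-\kappa$.
\end{itemize}
\end{theor}

The theorem of \cite{KUY} is the case $T=\infty$ of (i). When $\G$ is $\QQ$-simple, as for the moduli space $\mathcal A_g$, the only proper weakly special subdomain through a Hodge generic point is the point itself. Taking $\kappa=k$ and using \eqref{count} we get:

\begin{cor}\label{simple}
Suppose that $\G$ is $\QQ$-simple. For every $Y$ as above, every smooth Hodge generic point $y\in Y$ and every $d\ge1$,
$$C^{-1}d^{\,n/k}\ \le\ \tau_{Y,y}(d)\ \le\ C\,d^{\,n/k},\qquad C=C(S,e).$$
\end{cor}

In particular none of the exponents in Theorem~\ref{main} can be lowered. One would like to remove both hypotheses of the corollary, but the exponent $n/k$ survives the removal of neither. If $\G$ is not simple, the quotients $S_J$ of $S$ intervene as in Example~\ref{ex2}. We then determine the exponent at a very general point. Write $k_J$ for the dimension of the projection of $Y$ to the factor $X_J$ which uniformises $S_J$.

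\begin{theor}\label{general}
Let $S$ be any arithmetic variety and $Y\subset X$ an irreducible algebraic subvariety with Zariski dense image. Put
$$\mu(Y)=\max_{J\ne\emptyset}\ \frac{\dim S_J}{k_J}.$$
For $y$ outside a countable union of proper analytic subsets of $Y$, the ratio $\tau_{Y,y}(d)/d^{\mu(Y)}$ lies between two positive constants independent of $d$.
\end{theor}

At points which are not Hodge generic the exponent can jump.

\begin{prop}\label{jump}
There exist an arithmetic variety of dimension $4$ with $\QQ$-simple group, an algebraic subvariety $Y$ of dimension $3$ with Zariski dense image, and a smooth point $y\in Y$ such that $\tau_{Y,y}(d)\ge c\,d^{3/2}$ for some $c>0$ and all $d$.
\end{prop}

\begin{rems}
\begin{itemize}
\item[(a)] Before \cite{KUY}, the qualitative theorem was known for products of modular curves (Pila), for compact $S$ (Ullmo-Yafaev) and for $\mathcal A_g$ (Pila-Tsimerman). It has since been extended to mixed Shimura varieties \cite{Gao} and strengthened to Ax-Schanuel theorems \cite{MPT,BT1,BCFN}. For compact ball quotients Labourie and Mozes \cite{LM} replace the Zariski closure by the topological closure. These statements do not bound orders of contact. We use the Ax-Schanuel theorem as an input, so we do not give a new proof of \cite{KUY}.
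\item[(b)] Polynomial multiplicity estimates for foliations have been applied to Shimura varieties by Binyamini and Daw \cite{BD}, and we work on the same principal bundle. Part (i), and the case $\kappa=1$ of (ii), are within reach of the one-variable estimates of Nesterenko and Binyamini recalled below. Restricting to a curve cannot give an exponent smaller than $n$, by \eqref{count}. To our knowledge the cases $\kappa\ge2$, and with them Corollary~\ref{simple} and Theorem~\ref{general} for $k\ge2$, are new.
\item[(c)] We do not determine the exact exponent at points which are not Hodge generic, nor at every Hodge generic point when $\G$ is not simple. At such points we only have the upper bound of Theorem~\ref{main}.
\end{itemize}
\end{rems}

\subsection{Motivation: multiplicity estimates in several variables.}
Consider a polynomial vector field in dimension $m$ and a Zariski dense trajectory. Nesterenko \cite{Ne} showed that a polynomial of degree $d$ vanishes on the trajectory to order $O(d^m)$ at a non-singular point. This optimal estimate, and its version at singular points, is a basic tool of transcendence theory. Gabrielov \cite{Ga} found a topological approach, and Binyamini \cite{Bi1,Bi2} obtained uniform and multi-degree versions with the optimal exponent.

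For leaves of dimension $k$ one hopes for $O(d^{m/k})$. Estimates of this quality are known on commutative algebraic groups \cite{Ma,Ph}, where differentiation does not raise degrees. For general foliations, Gabrielov and Khovanskii \cite{GK} bounded isolated intersection multiplicities with an exponent equal to twice the ambient dimension; see \cite{BN} for non-isolated ones. We deduce Theorem~\ref{main} from an optimal estimate for foliations.

\begin{defi}\label{fol}
A {\em foliated variety of complexity at most $e$} consists of:
\begin{itemize}
\item[-] a smooth irreducible closed subvariety $P\subset\CC^N$, $N\le e$, whose ideal is generated in degree at most $e$;
\item[-] commuting vector fields $\xi_1,\dots,\xi_k$ on $P$, $k\geq1$, independent at every point, with polynomial coefficients of degree at most $e$;
\item[-] a subfamily $x$ of the coordinates of $\CC^N$.
\end{itemize}
We put $m=\dim P$ and denote by $n$ the transcendence degree of $x$ on $P$. The germ $L$ of the leaf through $p\in P$ is {\em non-degenerate} if every irreducible algebraic subvariety $Z\subset P$ satisfies
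$$\dim_p(Z\cap L)\le\max(0,\,k-\codim Z).$$
\end{defi}

\begin{theor}\label{foliated}
Suppose that $n>k$ and that $L$ is non-degenerate. A polynomial in $x$ of degree at most $d$, which is not zero on $P$, vanishes on $L$ at $p$ to order at most $C(e)\,d^{\,n/k}$.
\end{theor}

For $k=1$ non-degeneracy means Zariski density. For $k\ge2$ Zariski density is not enough, by Example~\ref{ex2}.

\subsection{Strategy of the proof of Theorem~\ref{main}.}
We bound one local invariant from above and from below. It is the $j$-multiplicity $j(I)$ of an ideal $I$ in the local ring $(\cO,\fm)$ of $L$ at $p$. It extends the Samuel multiplicity to ideals which need not be $\fm$-primary. Let $R(d,a)$ be the space of polynomials of degree at most $d$ in $x$ and at most $a$ in the other coordinates.

(i) In section~\ref{bundle} we attach a foliated variety to $(Y,y)$. The Ax-Schanuel theorem shows that its leaf is non-degenerate unless a curve of $Y$ through $y$ lies in a proper weakly special subdomain.

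(ii) In section~\ref{sec:upper} we prove the following upper bound, which is of independent interest.

\begin{theor}\label{upper}
Let $I\subset\fm$ be an ideal generated by elements of $R(d,a)$, $d\geq1$. If $I$ is $\fm$-primary, or if $L$ is non-degenerate, then $j(I)\le C(e,a)\,d^{\,n}$.
\end{theor}

\begin{rem}
The expression of a multiplicity as an Euler integral is due to Gabrielov and Khovanskii \cite{GK}. The idea of bounding such integrals by complex polar varieties instead of real Morse theory is Binyamini's, for $k=1$ \cite{Bi1}. We carry it out for all $k$ with characteristic cycles.
\end{rem}

(iii) Let $\tau(d)$ be the largest order on $L$ of a polynomial in $x$ of degree at most $d$ which is not zero on $P$. For such a polynomial $s$, let $I_r(s)\subset\cO$ be generated by the derivatives $\xi^\beta s$ with $|\beta|\le r$. If $s$ has order $T$ and $I_r(s)$ is $\fm$-primary, then $j(I_r(s))\ge(T-r)^k$. But to make this ideal primary one may need $r$ of the size of $d$, and Theorem~\ref{upper} is then too weak. The main new step, in section~\ref{sec:lower}, allows us to keep $r$ bounded.

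\begin{theor}\label{lower}
Suppose that $L$ is non-degenerate. There is $C_1=C_1(e)\ge1$ such that, for $r\ge1$ and $s$ as above of order $T>r$,
$$T\ \le\ j(I_r(s))^{1/k}+r+\frac rk\Big(\tau\big(C_1(d/r+1)\big)+C_1\Big).$$
\end{theor}

The proof dominates the singularities of $s$ by a polynomial of much smaller degree, supplied by Bombieri's theorem \cite{Bo}.

(iv) Theorems~\ref{upper} and~\ref{lower} give a recursion for $\tau$, which we solve in section~\ref{end}. Theorem~\ref{general} is proved separately in section~\ref{sec:general}, by the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL}.

\section{Notations}\label{not}
\begin{itemize}
\item $\G=\G_1\times\dots\times\G_h$ is an adjoint semisimple $\QQ$-group. Its $\QQ$-simple factors $\G_i$ have non-compact real points, and its symmetric space $X$ is Hermitian.
\item $\Gamma\subset\G(\QQ)$ is a neat arithmetic group acting holomorphically on $X$. The upper bounds above pass to any arithmetic group, since a finite cover only multiplies degrees by a constant.
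\item We fix projective embeddings of $S=\Gamma\backslash X$ and of the compact dual $X^\vee$. Constants may depend on them.
\item An irreducible algebraic subvariety $Y$ of $X$ is an irreducible analytic component of $X\cap\wt Y$, with $\wt Y\subset X^\vee$ irreducible and algebraic. The degree and the smooth points of $Y$ are those of $\wt Y$.
\item For $J\subset\{1,\dots,h\}$, $X_J$ is the corresponding factor of $X$, and $S_J$ is its quotient by the projection of $\Gamma$. We put $n_J=\dim S_J$.
\item A weakly special subdomain is an irreducible component of the preimage of a weakly special subvariety of $S$. Only countably many pass through a given point, since each is an orbit of a subgroup defined over $\QQ$. Those through a Hodge generic point are the fibres of the maps $X\to X_J$ (see \cite{Mo}).
\item Near $p$, the flows of the $\xi_i$ identify a foliated variety with a product $L\times B$ of polydiscs. The leaves are the fibres of the projection $u$ to $B$, and $u(p)=0$. The $\xi^\beta f/\beta!$ are the Taylor coefficients of $f$ along the leaves.
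\end{itemize}

\section{The foliated principal bundle}\label{bundle}

\subsection{The Ax-Schanuel theorem}
Let $\cP=\Gamma\backslash(X\times\G(\CC))$ be the standard principal bundle over $S$. Its horizontal leaves are the images of the sets $X\times\{g\}$. The bundle, its flat connection and the map
$$b:\cP\to X^\vee,\qquad [z,g]\mapsto g^{-1}z,$$
are algebraic \cite[chap.~III]{Mi}. The map $b$ is \'etale on each horizontal leaf and submersive on each fibre of $\cP\to S$.

\begin{theor}\label{AS}
Let $\Sigma$ be an irreducible analytic germ in $X$, contained in no weakly special subdomain other than $X$.
\begin{itemize}
\item[(a)] The dimensions of the Zariski closures of $\Sigma$ in $X^\vee$ and of $\pi(\Sigma)$ in $S$ add up to at least $n+\dim\Sigma$.
\item[(b)] The Zariski closure of $\{[z,1]:z\in\Sigma\}$ in $\cP$ has dimension at least $\dim\G+\dim\Sigma$.
\end{itemize}
\end{theor}

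Part (a) follows from \cite[Theorem 1.1]{MPT}. Part (b) is the version with derivatives of \cite{MPT}, in the form given in \cite[Theorem A]{BCFN} and \cite{BT2}.

\subsection{The leaf attached to $Y$}
\begin{prop}\label{leaf}
Let $Y$ have dimension $k\geq 1$ and degree at most $e$, and let $y$ be a smooth point of $Y$. There is a foliated variety $P$ of complexity bounded in terms of $S$ and $e$, whose coordinates $x$ have transcendence degree $\dim S$, and a leaf germ $(L,p)\simeq(Y,y)$ such that:
\begin{itemize}
\item[(a)] for each form $s$ of degree $d$, the function $s\circ\pi_{|Y}$ is the restriction to $L$ of a polynomial in $x$ of degree at most $d$;
\item[(b)] if $\dim_y(Y\cap X')=0$ for every weakly special subdomain $X'\ne X$ through $y$, then $L$ is non-degenerate.
\end{itemize}
\end{prop}

\begin{proof}
Cover $S$ by finitely many affine open sets, each contained in a standard chart of the projective space. Let $S_0$ be one which contains $\pi(y)$. Let $x$ be generators of its coordinate ring, including the standard coordinates. Let $Y_0$ be a smooth affine neighbourhood of $y$ in $\wt Y$ with \'etale coordinates $z_1,\dots,z_k$.

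Let $P$ be the component through $p=[y,1]$ of $b^{-1}(Y_0)\cap\cP_{|S_0}$. It is smooth and affine of dimension $k+\dim\G$, and it is submersive over $S_0$. Let $\xi_i$ be the horizontal lift of $\partial/\partial z_i$. The pairs $(\wt Y,y)$ form a bounded family, so all these choices can be made with bounded complexity. The leaf through $p$ is $\{[z,1]:z\in Y\}$, which gives (a).

For (b), let $\Sigma$ be a component of positive dimension of the germ $Z\cap L$. By hypothesis Theorem~\ref{AS}(b) applies to it. Thus $\dim\Sigma\le\dim Z-\dim\G=k-\codim Z$.
\end{proof}

\section{Bounding the $j$-multiplicity: proof of Theorem~\ref{upper}.}\label{sec:upper}

In this section constants depend only on $e$ and $a$.

\subsection{The $j$-multiplicity}
Write $H^0_\fm$ for the largest submodule of finite length. The integer $j(I)$, introduced by Achilles and Manaresi \cite{AM}, is defined by
\begin{equation}\label{defj}
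\length H^0_\fm(I^t/I^{t+1})=j(I)\,\frac{t^{k-1}}{(k-1)!}+o(t^{k-1}).
\end{equation}
For general elements $a_1,\dots,a_k$ of $I$ one has (\cite{AM}, \cite{NU})
\begin{equation}\label{formulaj}
j(I)=\length\ \cO\big/\big(((a_1,\dots,a_{k-1}):I^\infty)+(a_k)\big).
\end{equation}
Here general means that the classes of the $a_i$ lie in a certain dense Zariski open subset of $(I/\fm I)^k$.

\subsection{Euler characteristics of nearby fibres}
\begin{lem}\label{bezout}
Any $m$ elements of $R(d,a)$ have at most $Cd^n$ isolated common zeros on $P$, counted with multiplicity.
\end{lem}

\begin{proof}
Take the closure of $P$ in the product of two projective spaces given by $x$ and by the other coordinates. Let $H_1,H_2$ be the hyperplane classes. The number of isolated zeros is at most the degree of $(dH_1+aH_2)^m$ on this closure \cite[\S12.2]{Fu}. Since $x$ has transcendence degree $n$, the class $H_1^{n+1}$ vanishes there.
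\end{proof}

For a constructible function $\alpha(z,\eps)$ on $P\times\CC^*$, let $\psi\alpha$ be its specialisation at $\eps=0$. The facts we need about $\psi$ are recalled in appendix~\ref{app}.

\begin{lem}\label{euler}
Let $g$ be a polynomial in $\eps$, of any degree, with coefficients in $R(d,a)$. Then $|\psi\one_{\{g\ne0\}}(p)|\le Cd^n$.
\end{lem}

\begin{proof}
We may assume that $g$ is not zero on $P\times\CC$. Take general affine linear functions $z_1,\dots,z_m$ vanishing at $p$ as local coordinates on $P$, and let $\eta_1,\dots,\eta_m$ be the dual coordinates on $T^*P$. After multiplication by a polynomial of bounded degree which does not vanish at $p$, the fields $\partial_l=\partial/\partial z_l$ have polynomial coefficients of bounded degree.

Let $\Lambda_{\lambda,\eps}\subset T^*P$ be the graph of $\lambda\,d\log g(\cdot,\eps)$. By (A2) and (A3), the characteristic cycle of $(-1)^m\psi\one_{\{g\ne0\}}$ is the effective cycle
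$$\Lambda=\lim_{\eps\to0}\ \lim_{\lambda\to0}\Lambda_{\lambda,\eps}.$$
By (A4) it suffices to bound, for $0\le i\le m$, the number of isolated intersections of $\Lambda$ with the subspace $A_i$ defined there. These are proper intersections, so they persist in $\Lambda_{\lambda,\eps}\cap A_i$ for suitable small $\lambda$ and $\eps$. There they are isolated solutions of
$$z_l=w_l\ \ (l\le i),\qquad \lambda\,\partial_{i+1}g=g,\qquad\partial_lg=0\ \ (l>i+1),$$
where the middle equation is absent if $i=m$. After clearing denominators, these are $m$ equations in $R(d+C,a+C)$. Lemma~\ref{bezout} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{upper}}
By a theorem of Tougeron \cite[chap.~VII]{To} (see also \cite{GK}), there is $\nu=\nu(e)$ with the following property. Among the $\nu$-jets of maps $(\CC^k,0)\to\CC^k$, those having a zero of multiplicity greater than $\nu$, possibly infinite, form an algebraic set of codimension greater than $m+1$.

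Let $f=(f_1,\dots,f_k)$ consist of general linear combinations of the given generators of $I$. Let $Q=(Q_1,\dots,Q_k)$ consist of general polynomials of degree at most $\nu$ on $\CC^N$. For $(z,\eps)\in P\times\CC^*$ let $\alpha(z,\eps)$ be the multiplicity of $z$ as a zero of $f-\eps Q$ on the leaf through $z$. It is $0$ if $z$ is not a zero.

For fixed $(z,\eps)$, the $\nu$-jet of $f-\eps Q$ along the leaf is a surjective affine function of $Q$. Hence the triples $(z,\eps,Q)$ with $\alpha>\nu$ have codimension greater than $m+1=\dim(P\times\CC^*)$. As $Q$ is general, $\alpha\le\nu$ everywhere. We will prove that
\begin{equation}\label{two}
|\psi\alpha(p)|\le Cd^n\qquad\text{and}\qquad\psi\alpha(p)=j(I).
\end{equation}

The condition $\alpha\ge i$ says that the ideal generated by $f-\eps Q$ has codimension at least $i$ in the algebra of $(i-1)$-jets along the leaf. This is the vanishing of certain minors in a matrix of bounded size, whose entries are Taylor coefficients of $f-\eps Q$. So it is given by boundedly many equations $g_l=0$, with $g_l\in R(Cd,C)[\eps]$. Now
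$$\alpha=\sum_{i=1}^{\nu}\one_{\{\alpha\ge i\}},\qquad \one_{\{g_1=\dots=g_t=0\}}=\prod_{l=1}^t\big(1-\one_{\{g_l\ne0\}}\big).$$
Expanding the products, $\alpha$ is a signed sum of boundedly many functions $\one_{\{g\neq0\}}$ with $g\in R(Cd,C)[\eps]$. Lemma~\ref{euler} gives the first half of \eqref{two}.

Let $\cW\subset P\times\CC$ be the closure of $\{f=\eps Q,\ \eps\ne0\}$, and let $W_0$ be its fibre over $\eps=0$. Since $\alpha$ is finite, the other fibres have dimension at most $m-k$. The same is therefore true of the algebraic set $W_0$. We claim that $W_0\cap L\subset\{p\}$ near $p$. If $L$ is non-degenerate, this follows from the definition. If $I$ is $\fm$-primary, it holds because $W_0\subset\{f=0\}$ and $f$ has an isolated zero on $L$.

After shrinking $L$, then $B$ and a disc $\Delta\ni0$, the map $(u,\eps):\cW\to B\times\Delta$ is thus proper and finite, with no point other than $(p,0)$ above $(0,0)$. By conservation of number, the sum of $\alpha$ over a fibre above $B\times(\Delta\setminus\{0\})$ is a constant $M$. Specialisation commutes with proper direct images (A1), so $\psi\alpha(p)=M$.

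We compute $M$ on $L$. The $Q_i$ are units at $p$. Put
$$a_i=\frac{f_i}{Q_i}-\frac{f_k}{Q_k}\quad(i<k),\qquad a_k=\frac{f_k}{Q_k}.$$
These are general elements of $I$, and the system $f=\eps Q$ reads $a_1=\dots=a_{k-1}=0$, $a_k=\eps$. For $\eps\ne0$ its solutions are not zeros of $I$. They therefore lie on the scheme defined by $(a_1,\dots,a_{k-1}):I^\infty$, which is empty or a curve without embedded points. On this curve, the number of solutions of $a_k=\eps$ which tend to $p$ is the length in \eqref{formulaj}. Hence $M=j(I)$, and \eqref{two} is proved. \qed

\begin{cor}\label{crude}
If $s\in R(d,a)$ is not zero on $L$, its order at $p$ is at most $Cd^n$.
\end{cor}

\begin{proof}
Assume $s(p)=0$. Take $k-1$ general affine linear functions vanishing at $p$. They cut out on $L$ a smooth curve on which $s$ has the same order as on $L$. Together with $s$ they generate an $\fm$-primary ideal whose multiplicity is this order.
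\end{proof}

\section{Singularities along the leaf: proof of Theorem~\ref{lower}.}\label{sec:lower}

In this section $L$ is non-degenerate, and $\ord$ is the order on $L$ at $p$. No hypersurface of $P$ contains $L$, so $\tau$ is finite by Corollary~\ref{crude}. We fix $s$ and $r$ as in Theorem~\ref{lower}, and put $I=I_r(s)$ and $c=2k/r$.

\subsection{An auxiliary polynomial of small degree}
\begin{lem}\label{aux}
There is a polynomial $q$, not zero on $P$, such that $|q|^2|s|^{-2c}$ is integrable on a neighbourhood of $p$ in $P$ and
$$\ord q\le\tau\big(C_1(d/r+1)\big)+C_1,\qquad C_1=C_1(e).$$
\end{lem}

\begin{proof}
Constants depend only on $e$. Let $S_0$ be the Zariski closure of $x(P)$, and let $\ell:S_0\to\CC^n$ be a general linear projection. It is finite, of bounded degree. The norm $s'$ of $s$ under $\ell$ is a non-zero polynomial on $\CC^n$ of degree at most $Cd$. Moreover $s$ divides $s'\circ\ell$ in the coordinate ring of $S_0$.

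Apply Bombieri's theorem (\cite{Bo}, \cite[Theorem 4.4.4]{Ho}) to the plurisubharmonic function $2c\log|s'|$. It gives an entire function $q_0\ne0$ with
$$\int_{\CC^n}|q_0|^2\,|s'|^{-2c}\,(1+|w|^2)^{-3n}<\infty .$$
By the mean value inequality, $q_0$ is a polynomial of degree at most $c\deg s'+3n$.

Complete $\ell\circ x$ by $m-n$ coordinates to a generically finite map $P\to\CC^m$. Up to a unit at $p$, its Jacobian is a polynomial $D$ of bounded degree which is not zero on $P$. Put $q=D\cdot(q_0\circ\ell\circ x)$. The change of variables formula gives the integrability. Finally $\ord D$ is bounded by Corollary~\ref{crude}.
\end{proof}

\subsection{Integral dependence away from $p$}
\begin{lem}\label{integral}
At every point of $L\setminus\{p\}$ close to $p$, the function $q^r$ is integral over $I^k$.
\end{lem}

\begin{proof}
Let $\cI\subset\cO_P$ be the ideal sheaf generated by the $\xi^\beta s$ with $|\beta|\le r$, and put $\|\cI\|=\max_{|\beta|\le r}|\xi^\beta s|$. We first show that
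\begin{equation}\label{bounded}
|q|^r/\|\cI\|^k\ \text{ is locally bounded on almost every leaf of }L\times B .
\end{equation}
By Fubini's theorem, $|q|^2|s|^{-2c}$ is integrable on almost every leaf. Fix such a leaf. Let $z$ be in a compact part of it and let $\delta>0$ be small, with $\|\cI\|(z)\le\delta$. By Taylor's formula $|s|=O(\delta)$ on the ball $U$ of centre $z$ and radius $\delta^{1/r}$ in the leaf. The mean value inequality gives
$$|q(z)|^2\ll\delta^{-2k/r}\int_U|q|^2\ll\delta^{-2k/r+2c}\int_U|q|^2|s|^{-2c}\ll\delta^{2k/r},$$
with constants independent of $z$ and $\delta$. This proves \eqref{bounded}.

Let $\rho:P'\to P$ be the normalised blow-up of $\cI$. Call a prime divisor $E\subset P'$ {\em bad} if $r\ord_Eq<k\ord_E\cI$. There are finitely many bad divisors, and outside their images $q^r$ is integral over $\cI^k$. Integral dependence is preserved by restriction to $L$. So it suffices to prove that the algebraic variety $Z=\rho(E)$ satisfies $\dim_p(Z\cap L)\le0$ whenever $E$ is bad.

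Suppose not. By non-degeneracy $\dim_p(Z\cap L)=\dim Z-\dim B$, so $u:Z\to B$ is open at $p$. Hence $u\circ\rho$ is submersive on a non-empty open subset of $E$. Choose a point of this subset at which $P'$ and $E$ are smooth, and which lies on no other divisor of zeros of $q$ or of $\cI$. Near this point the fibres of $u\circ\rho$ are transverse to $E$. On each of them $|q|^r/\|\cI\|^k$ tends to infinity along $E$. These fibres map into leaves, and the leaves so obtained fill an open subset of $B$. This contradicts \eqref{bounded}.
\end{proof}

\subsection{Proof of Theorem~\ref{lower}}
Put $\theta=T-r-\frac rk\ord q$. By Lemma~\ref{aux} it is enough to show that $j(I)\ge\theta^k$ when $\theta>0$.

Let $t\ge1$ and $F=q^{r(t+1)}$. By Lemma~\ref{integral}, $F$ is integral over $I^{kt+k}$ on $L\setminus\{p\}$. As $L$ is smooth of dimension $k$, the Brian\c con-Skoda theorem \cite{BS} shows that $F$ belongs to $I^{kt}$ there. So the class of $F$ lies in $H^0_\fm(\cO/I^{kt})$.

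The submodule generated by this class is isomorphic to $\cO/(I^{kt}:F)$. Since $I\subset\fm^{T-r}$, every element of $(I^{kt}:F)$ has order at least
$$kt(T-r)-r(t+1)\ord q=kt\,\theta-r\ord q.$$
Therefore, as $t\to\infty$,
$$\length H^0_\fm(\cO/I^{kt})\ \ge\ \frac{(kt\,\theta)^k}{k!}+o(t^k).$$
On the other hand $H^0_\fm$ is left exact, so \eqref{defj} gives
$$\length H^0_\fm(\cO/I^{kt})\ \le\ \sum_{i<kt}\length H^0_\fm(I^i/I^{i+1})=j(I)\,\frac{(kt)^k}{k!}+o(t^k).$$
(This is the inequality between the $\eps$-multiplicity and the $j$-multiplicity of Ulrich and Validashti \cite{UV}.) Comparing the two estimates yields $j(I)\ge\theta^k$. \qed

\section{End of the proof of Theorem~\ref{main}.}\label{end}

\subsection{Proof of Theorem~\ref{foliated}}
Put $\mu=n/k>1$. Choose $r=r(e)\ge4C_1$ so large that
$$\frac rk\Big(\frac{2C_1}{r}\Big)^{\mu}\le\frac12 .$$
The ideal $I_r(s)$ is generated by elements of $R(d+re,re)$. By Theorem~\ref{upper}, $j(I_r(s))^{1/k}=O(d^\mu)$ with a constant depending only on $e$. Theorem~\ref{lower} now gives $C_2=C_2(e)$ such that, for real $d\ge r$,
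$$\tau(d)\ \le\ C_2\,d^\mu+\frac rk\,\tau\Big(\frac{2C_1d}{r}\Big).$$
By Corollary~\ref{crude} we can choose $K=K(e)\ge2C_2$ with $\tau(r)\le K$. We prove $\tau(d)\le Kd^\mu$ for all real $d\ge1$, by induction on $\lfloor d\rfloor$. It holds for $d\le r$. For $d>r$ we have $1\le2C_1d/r\le d/2$, so
$$\tau(d)\le C_2d^\mu+\tfrac12Kd^\mu\le Kd^\mu .$$
This proves Theorem~\ref{foliated}. \qed

\subsection{Proof of Theorem~\ref{main}}
(i) If one of the forms defining $V$ does not vanish on $\pi(Y)$, then $T\le Cd^n$ by Proposition~\ref{leaf}(a) and Corollary~\ref{crude}. Otherwise $\pi(Y)\subset V$, and \cite{KUY} applies.

(ii) Assume that $\dim_y(Y\cap X')\le k-\kappa$ for every weakly special subdomain $X'\ne X$ through $y$. As $V\ne S$, one of its defining forms $s$ is not zero on $S$. We must show that $\ord_ys\le Cd^{n/\kappa}$. If $\kappa=n$ then $Y=X$, and this is B\'ezout's inequality on $S$. So let $\kappa<n$.

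Cut $Y$ by $k-\kappa$ very general hyperplanes through $y$, and let $Y'$ be the component through $y$. It has dimension $\kappa$ and degree at most $e$, and it is smooth at $y$. There are only countably many $X'$, so $Y'$ meets each of them in dimension $0$ at $y$. By Proposition~\ref{leaf}(b) the leaf attached to $Y'$ is non-degenerate. Theorem~\ref{foliated} bounds the order of $s$ on $Y'$ by $Cd^{n/\kappa}$, and the order on $Y$ is not larger. \qed

\begin{rem}
Theorem~\ref{foliated} also applies when $x$ consists of all the coordinates of $P$. In the situation of Corollary~\ref{simple} it gives the optimal exponent $1+(\dim\G)/k$ for all regular functions on $P$. On $L$ these involve the coordinates of $X$, automorphic functions and their derivatives. For the modular curve the exponent is $4$, as in \cite{Ne}.
\end{rem}

\section{General and special points.}\label{sec:general}

\subsection{Proof of Theorem~\ref{general}}
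Write $\mu=\mu(Y)$. Note that $\mu\geq n/k\ge1$ and that $n_J\le\mu k_J$ for all $J$.

For the lower bound, apply \eqref{count} to the projection of $Y$ in $X_J$, at a smooth point. Local coordinates of $S_J$ are rational functions on $S$. So a polynomial of degree $d$ in them gives a form of degree $O(d)$ on $S$ with the same order. Hence $\tau_{Y,y}(d)\gg d^{n_J/k_J}$.

We turn to the upper bound. Let $E$ be the space of forms of degree $d$ on $S$ and put $K_t(y)=\{s\in E:\ord_ys\ge t\}$. For very general $y$, all these spaces have minimal dimension, for every $d$. So $\tau_{Y,y}(d)$ takes a value $T$ which does not depend on $y$, and we may compute it on a small ball $U\subset Y$ over which the $K_t$ are holomorphic subbundles of $U\times E$.

We view a section of $K_t$ as a function $\sigma(y,v)$ on $U\times S_0$, where $S_0$ is an affine chart containing $\pi(U)$. Then $\sigma(y,\pi(y'))$ vanishes to order $t$ along $y'=y$. Hence {\em the first derivatives of $\sigma$ with respect to $y$ are sections of $K_{t-1}$}.

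Let $\cZ_t\subset U\times S_0$ be the common zero set of the sections of $K_t$. For $1\le t\le T$ these sets are proper, increase with $t$, and contain the graph $\Pi$ of $\pi$. Put $w=\lfloor(T-1)/n\rfloor$. The largest dimension of a component of $\cZ_t$ containing $\Pi$ lies in $[k,k+n-1]$. It is therefore the same for two consecutive members $t$ and $t-w$ of the sequence $T,T-w,\dots,T-nw$. So $\cZ_t$ and $\cZ_{t-w}$ have a common component $\cZ\supset\Pi$ of this largest dimension. Write it as $k+n-c$, with $c\ge1$, and let $k-i$ be the dimension of the general fibre of $\cZ\to S_0$. We prove that
\begin{equation}\label{ci}
\frac{w^i}{i!}\le d^{\,c}\deg S\qquad\text{and}\qquad c\le\mu\, i .
\end{equation}
These inequalities give $i\geq 1$ and $T=O(d^\mu)$, as required.

Let $(y,v)$ be a general point of $\cZ$. Near $v$, the fibre $Z_y$ of $\cZ$ is a smooth component, of codimension $c$, of the base locus of $K_t(y)$. Choose a submanifold $N\subset U$ of dimension $i$ through $y$, transverse to the fibre of $\cZ\to S_0$. Near $(y,v)$, the set $\cZ\cap(N\times S_0)$ is the graph of a submersion $Z'\to N$, where $Z'$ is a submanifold of $S_0$ in which $Z_y$ has codimension $i$.

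If $\sigma$ is a section of $K_t$, its derivatives in $y$ of order at most $w$ are sections of $K_{t-w}$, so they vanish on $\cZ$. Thus $\sigma_{|N\times Z'}$ vanishes to order $w+1$ along this graph, and $\sigma(y,\cdot)_{|Z'}$ vanishes to order $w+1$ along $Z_y$. The base scheme of $K_t(y)$ therefore has length at least $\binom{w+i}{i}$ along $Z_y$. By B\'ezout's inequality this length is at most $d^c\deg S$. This is the first half of \eqref{ci}.

For the second half consider $\mathcal R=\{(y,y')\in U\times U:(y,\pi(y'))\in\cZ\}$. It contains the diagonal. At each point of the diagonal, its fibre over $y'$ has dimension at least $k-i$, by semicontinuity. So $\mathcal R$ has dimension at least $2k-i$ along the diagonal, and its fibre over $y$ has dimension at least $k-i$ at $y$.

Now take $y$ very general, in particular Hodge generic. The base locus $V$ of $K_t(y)$ is algebraic, of codimension $c$ at $\pi(y)$. We have just seen that $Y\cap\pi^{-1}V$ contains an irreducible germ $\Sigma$ at $y$ of dimension at least $k-i$. The smallest weakly special subdomain containing $\Sigma$ is a fibre of some $X\to X_J$. This fibre meets $Y$ in dimension $k-k_J$ at $y$. Let $F$ be its image in $S$, and let $c'$ be the codimension of $V\cap F$ in $F$ at $\pi(y)$. Theorem~\ref{AS}(a), applied in $F$, gives $k-i\le k-k_J-c'$. Hence
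$$c\ \le\ n_J+c'\ \le\ \mu\,(k_J+c')\ \le\ \mu\, i .$$
This proves \eqref{ci} and Theorem~\ref{general}. \qed

\subsection{Proof of Proposition~\ref{jump}}
Consider the Hermitian form
$$|z_1|^2-\sqrt2\,|z_2|^2+\sqrt2\,|z_3|^2$$
for the extension $\QQ(\sqrt2,\sqrt{-1})/\QQ(\sqrt2)$. It has signature $(2,1)$ at both real places. Its projective unitary group gives a $\QQ$-simple group $\G$, and $X=\mathbb B\times\mathbb B$ is a product of two complex $2$-balls.

Let $\Gamma'$ be the part of $\Gamma$ which comes from the special unitary group of the plane $z_3=0$. This plane has signature $(1,1)$ at the first place and is definite at the second. So $\Gamma'$ acts freely and cocompactly on a disc $\Delta$ in the first ball. On the second ball it acts by unitary linear maps fixing a point $o$.

Put $Y=\Delta\times\mathbb B$. Its image is dense in $S$, because $\Gamma$ projects densely to the automorphism group of the first ball. The manifold $\Gamma'\backslash Y$ maps holomorphically to $S$. It contains the compact curve $D=\Gamma'\backslash(\Delta\times\{o\})$, whose conormal bundle $\mathcal N$ is flat and unitary of rank $2$. Let $\mathcal L$ be the pull-back of $\cO(1)$ to $D$, and $l>0$ its degree.

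A flat unitary bundle twisted by a line bundle of negative degree has no non-zero section. Imposing vanishing at $dl+1$ points, we get
$$h^0(D,\mathcal L^d\otimes\mathrm{Sym}^i\mathcal N)\le(i+1)(dl+1).$$
So vanishing to order $T$ along $D$ imposes $O(T^2d)$ linear conditions on forms of degree $d$. These forms span a space of dimension greater than $d^4/24$ on $S$. Hence $\tau_{Y,y}(d)\gg d^{3/2}$ at every point $y$ of $\Delta\times\{o\}$. \qed

\appendix

\section{Constructible functions}\label{app}
Let $M$ be a complex manifold of dimension $m$. A constructible function on $M$ has a unique expression $\alpha=\sum_Z(-1)^{\dim Z}m_Z\Eu_Z$ in terms of local Euler obstructions. Its characteristic cycle is $\Ch(\alpha)=\sum_Zm_Z[T^*_ZM]$. We use the following standard results.

\smallskip
(A1) Let $\alpha$ be a constructible function on the product of $M$ and a disc. Define $\psi\alpha(p)$ as the integral of $\alpha(\cdot,\eps)$, with respect to the Euler characteristic, over the ball of centre $p$ and radius $\delta$, for $0<|\eps|\ll\delta\ll1$. The operation $\psi$ is linear, does not depend on the values of $\alpha$ at $\eps=0$, and commutes with proper direct images \cite{Ve}.

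\smallskip
(A2) One has $\Ch(\psi\alpha)=\lim_{\eps\to0}\Ch(\alpha(\cdot,\eps))$ \cite{Sa,Gi}.

\smallskip
(A3) If $g$ is holomorphic and not zero, $\Ch\big((-1)^m\one_{\{g\ne0\}}\big)$ is the limit as $\lambda\to0$ of the graph of $\lambda\,d\log g$ \cite[\S3]{Gi}.

\smallskip
(A4) In a chart centred at $p$, take general linear coordinates $z_1,\dots,z_m$. For $i<\dim Z$ let $Z_i$ be the closure of the critical locus of $(z_1,\dots,z_{i+1})$ on the smooth part of $Z$, and put $Z_{\dim Z}=Z$. This polar variety is empty or of dimension $i$, and $(z_1,\dots,z_i)$ is finite on it at $p$. The formula of L\^e and Teissier \cite{LT} is
$$\Eu_Z(p)=\sum_i(-1)^{\dim Z-i}\mult_pZ_i .$$
For general small $w\in\CC^i$, define an $m$-dimensional subspace of $T^*M$ by
$$A_i=\{z_l=w_l\ \ (l\le i),\quad\eta_{i+1}=1,\quad\eta_l=0\ \ (l>i+1)\},$$
with no condition on $\eta$ if $i=m$. Each of the points of $Z_i$ above $w$ carries one point of $T^*_ZM\cap A_i$, and there are at least $\mult_pZ_i$ of them. For general choices these intersections are isolated in the whole of $\Ch(\alpha)\cap A_i$. Consequently, if $\Ch(\alpha)$ is effective, $|\alpha(p)|$ is at most the sum over $i$ of the numbers of isolated points of $\Ch(\alpha)\cap A_i$, counted with multiplicity.

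\end{document}
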